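\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\UU}{\mathcal U}
\newcommand{\XX}{\mathcal X}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\I}{\mathrm{I}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\tw}{tw}

\begin{document}

\title{On symplectic structures of Horikawa surfaces}
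\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For odd $r\geq 3$, the minimal complex surfaces of general type with $K^2=8r-8$ and $p_g=4r-2$ form two deformation classes. Whether the two classes are diffeomorphic is a question that goes back to Horikawa. We prove that they are, and that their canonical symplectic structures are symplectomorphic. In particular, the canonical symplectic structure of a simply connected surface of general type does not determine its deformation type.
\end{abstract}
\maketitle

\section{Introduction and statement of results}\label{s:intro}

A \emph{Horikawa surface} is a minimal complex surface of general type on the Noether line $K^2=2p_g-4$. Two compact complex surfaces are \emph{deformation equivalent} if they are fibers of a smooth proper family over a connected base.

A \emph{canonical symplectic form} on a surface with ample canonical bundle is a K\"ahler form in the class $K=-c_1$. By Moser's theorem, the resulting symplectic four--manifold depends neither on the form chosen nor on the member of a connected family of such surfaces. Catanese~\cite{Ca} extended this construction to a deformation invariant of all minimal surfaces of general type, the \emph{canonical symplectic structure}.

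Let $\F_n$ be the Hirzebruch surface with a section $\Delta$ of square $-n$, and let $f$ be the class of a fiber.

{\bf Definition.} Let $r\geq 2$. We denote by $X_\I(r)$ the double cover of $\F_0$ branched along a smooth curve in $|6\Delta+4rf|$. We denote by $X_\II(r)$ the double cover of $\F_{2r}$ branched along the disjoint union of $\Delta$ and a smooth curve in $|5\Delta+10rf|$.

Both surfaces have $K^2=8r-8$ and $p_g=4r-2$, and $K$ is ample when $r\geq 3$. Horikawa~\cite{Ho} proved that the surfaces on the Noether line are simply connected, and classified them as follows.
\begin{enumerate}
\item[(H1)] If $K^2$ is not divisible by $8$, there is one deformation class.
\item[(H2)] If $K^2=8r-8$, there are exactly two deformation classes, represented by $X_\I(r)$ and $X_\II(r)$.
\item[(H3)] If $r$ is even, the intersection form of $X_\II(r)$ is even and that of $X_\I(r)$ is odd. If $r$ is odd, the two forms are isomorphic.
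\end{enumerate}

By Freedman's theorem~\cite{Fr}, $X_\I(r)$ and $X_\II(r)$ are homeomorphic when $r$ is odd. The \emph{Horikawa problem} asks whether they are diffeomorphic; see~\cite[Problem~4.101]{Ki} and~\cite{Au2}. Seiberg--Witten invariants do not distinguish them. Auroux~\cite{Au2} studied the symplectic version of the problem for $r=3$, and showed that the two surfaces are related by a Luttinger surgery. Rana and Rollenske~\cite{RR} showed that the two components of the moduli space meet in its stable compactification, at non--normal surfaces. Normal degenerations are studied in~\cite{MNU, AEHK}. To our knowledge, the problem has not been settled for any odd $r$.

We solve both the smooth and the symplectic problem.

\begin{theorem}\label{t:main}
Let $r\geq 3$ be odd. Then $X_\I(r)$ and $X_\II(r)$, endowed with canonical symplectic forms, are symplectomorphic. In particular, they are orientation preserving diffeomorphic.
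\end{theorem}

The first case is $K^2=16$, $p_g=10$. The theorem has the following consequences.

\begin{cor}\label{c:main}
\leavevmode
\begin{enumerate}
\item[(a)] Two Horikawa surfaces are orientation preserving homeomorphic if and only if they are orientation preserving diffeomorphic, if and only if their canonical symplectic structures are symplectomorphic.
\item[(b)] There are infinitely many pairs of simply connected surfaces with ample canonical bundle which are canonically symplectomorphic but not deformation equivalent.
\item[(c)] For odd $r\geq3$, the symplectic manifold $X_\I(r)$ contains a symplectic sphere of square $-r$. It carries two genus two Lefschetz fibrations with symplectic fibers whose monodromy groups are not conjugate.
\end{enumerate}
\end{cor}

Manetti~\cite{Ma} found diffeomorphic surfaces of general type which are not deformation equivalent, and Catanese~\cite{Ca} proved that they are canonically symplectomorphic. These surfaces are not simply connected. Catanese and Wajnryb~\cite{CW} gave simply connected examples which are diffeomorphic, leaving open whether they are canonically symplectomorphic. Corollary~\ref{c:main}(b) shows that the phenomenon does occur among simply connected surfaces.

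Theorem~\ref{t:main} may be compared with the local theory. Extending work of McDuff~\cite{McD}, Lisca~\cite{Li} classified the symplectic fillings of lens spaces with their standard contact structures. He conjectured that the minimal fillings are the Milnor fibers of the smoothing components of the corresponding cyclic quotient singularity, and this was proved in~\cite{NP}. Thus, for these singularities, symplectic topology relative to the boundary recovers the components of the deformation space. Our theorem says that the global analogue fails already on the Noether line.

Fillings of lens spaces also underlie the proof. For $r\geq3$, the only minimal filling of the standard $L(2r,1)$ is the disk bundle of Euler number $-2r$. Each of $X_\I(r)$ and $X_\II(r)$ contains a double branched cover of this filling, with the same complement. As in~\cite{McD, Li}, we compactify these pieces to rational surfaces. Both manifolds then become symplectic sums of an elliptic surface $E$ and a ruled surface $Q$ along a hyperelliptic curve $C$. The two gluing maps differ by a twist of the normal bundle of $C$, measured by a class in $H^1(C;\Z)$.

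Deformations of $(Q,C)$ absorb all even twists. The main point is that \emph{symplectic} deformations of $(E,C)$ absorb all twists divisible by $3r-2$. To produce them, we degenerate $C$ to a curve with two nodes exchanged by the hyperelliptic involution, and we rotate the smoothing parameter of only one node. When $r$ is odd, $2$ and $3r-2$ are coprime, so every twist is absorbed.

The idea of absorbing a gluing map into the monodromy of one summand comes from work on fiber sums of Lefschetz fibrations~\cite{Au1, CW}. The degenerations we use are closely related to those of~\cite{RR}.

Section~\ref{s:cor} deduces Corollary~\ref{c:main} from Theorem~\ref{t:main}. Section~\ref{s:sums} treats symplectic sums in families, and Section~\ref{s:degen} writes both Horikawa surfaces as sums. In Section~\ref{s:loops} we construct the deformations of $(E,C)$. The proof of Theorem~\ref{t:main} is completed in Section~\ref{s:proof}.

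\section{The proof of Corollary~\ref{c:main}}\label{s:cor}

\begin{proof}[Proof of Corollary~\ref{c:main}]
(a) It suffices to show that two orientation preserving homeomorphic Horikawa surfaces are canonically symplectomorphic. They have the same $K^2$, since $K^2$ is determined by the Euler characteristic and the signature. If they are deformation equivalent, we are done. Otherwise, by (H1)--(H3), they are deformation equivalent to $X_\I(r)$ and $X_\II(r)$ for some odd $r$, and Theorem~\ref{t:main} applies.

(b) This follows from Theorem~\ref{t:main} and (H2).

(c) The ramification curve over $\Delta$ in $X_\II(r)$ is a holomorphic sphere of square $-r$. For general branch curves, the rulings of $\F_0$ and $\F_{2r}$ induce holomorphic genus two Lefschetz fibrations on $X_\I(r)$ and $X_\II(r)$. Their monodromy groups permute the six Weierstrass points of a fiber. The action is transitive in the first case, because the branch curve is irreducible. It has a fixed point in the second. Now transport the sphere and the second fibration to $X_\I(r)$ by Theorem~\ref{t:main}.
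\end{proof}

\section{Families of symplectic sums}\label{s:sums}

We need two facts about symplectic sums. The first upgrades a deformation of sums to a symplectomorphism, and the second recognizes a smoothing as a sum. We identify surfaces in a four--manifold with their Poincar\'e duals, and write $K$ for minus the first Chern class.

\begin{defi}\label{d:datum}
A \emph{gluing datum} consists of:
\begin{itemize}
\item closed symplectic four--manifolds $(E,\om_E)$ and $(Q,\om_Q)$ containing closed connected symplectic surfaces $C_E$ and $C_Q$, such that $C_E^2=-C_Q^2\neq0$ and
\begin{equation}\label{e:classes}
[\om_E]=K_E+\tfrac12C_E,\qquad [\om_Q]=K_Q+\tfrac32C_Q;
\end{equation}
\item an orientation preserving diffeomorphism $\varphi\colon C_E\to C_Q$;
\item a trivialization $\psi$ of $\nu_E\otimes\varphi^*\nu_Q$, where $\nu_E$ and $\nu_Q$ are the normal bundles of the two surfaces.
\end{itemize}
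\end{defi}

By the adjunction formula, $C_E$ and $C_Q$ have the same area. Moser's method, applied to the linear path of area forms, isotopes $\varphi$ to a symplectomorphism, and we carry $\psi$ along the isotopy. We then write $C$ for both surfaces.

The \emph{symplectic sum} $(X,\om)$ of the datum is now defined~\cite{Go, MW}. We use the version which is inverse to symplectic cutting~\cite{Le}. Thus $X$ contains a neck $Y\times(-\delta,\delta)$, where $\pi\colon Y\to C$ is the unit normal bundle, and on the neck
\begin{equation}\label{e:neck}
\om=\pi^*\om_C+d(s\alpha).
\end{equation}
Here $s\in(-\delta,\delta)$ and $\alpha$ is a connection form. Cutting along $Y=Y\times\{0\}$ gives back the datum, and $X\setminus Y$ is symplectomorphic to $(E\setminus C)\sqcup(Q\setminus C)$.

The construction involves a connection and germs of symplectic tubular neighborhoods. These choices form a connected space and can be made with parameters. Hence, given a smooth path of gluing data, any sums of its two endpoints are joined by a smooth family of sums.

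\begin{lem}\label{l:path}
Let $(X_0,\om_0)$ and $(X_1,\om_1)$ be sums of the endpoints of a smooth path of gluing data. Then $X_0$ and $X_1$ are orientation preserving diffeomorphic. If $[\om_i]=K_{X_i}$ for $i=0,1$, they are symplectomorphic.
\end{lem}

\begin{proof}
Trivialize the family of sums compatibly with the necks and their projections to $C$. This gives the diffeomorphism, and a path of symplectic forms $\om_t$ on a fixed manifold $X$, each of the form~\eqref{e:neck} on a fixed neck.

Let $v_t=[\om_t]-K_X$, and assume that $v_0=v_1=0$. By~\eqref{e:classes}, $v_t$ vanishes on both components of $X\setminus Y$. So it lies in the image of the Mayer--Vietoris map $H^1(Y;\R)\to H^2(X;\R)$. Since $Y$ has nonzero Euler number, $H^1(Y;\R)=\pi^*H^1(C;\R)$.

Fix a function $\chi(s)$ which equals $0$ near $-\delta$ and $1$ near $\delta$. Using a linear right inverse of the Mayer--Vietoris map on its image, we find closed one--forms $\theta_t$ on $C$, depending smoothly on $t$, such that
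\[
v_t=[d\chi\wedge\pi^*\theta_t],\qquad \theta_0=\theta_1=0.
\]
Set $\om_t'=\om_t-d\chi\wedge\pi^*\theta_t$. On the neck, $\om_t$ is the sum of $ds\wedge\alpha$ and a horizontal two--form. It follows that $\om_t'\wedge\om_t'=\om_t\wedge\om_t$. Thus $\om'_t$ is a path of symplectic forms from $\om_0$ to $\om_1$ in the constant class $K_X$, and Moser's theorem applies.
\end{proof}

\begin{defi}\label{d:holo}
A gluing datum is \emph{holomorphic} if $E$ and $Q$ are complex surfaces, $\om_E$ and $\om_Q$ tame the complex structures, $C_E$ and $C_Q$ are complex curves, and $\varphi$ and $\psi$ are holomorphic.
\end{defi}

The taming symplectic forms in a given class form a convex set, and a holomorphic $\psi$ is unique up to a constant. Changing these choices therefore amounts to a path of gluing data.

The next lemma is a standard description of a smoothing (compare~\cite{IP}). We include the argument in order to keep track of the cohomology classes and of $\psi$.

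\begin{lem}\label{l:smoothing}
Let $t\colon\XX\to D$ be a proper holomorphic map from a smooth threefold to a disk. Suppose that $t^{-1}(0)$ is a reduced union of two smooth surfaces $E$ and $Q$, meeting transversely along a connected curve $C$ of nonzero self--intersection. Suppose also that $K_E+\frac12C$ and $K_Q+\frac32C$ are ample. Then a nearby fiber has ample canonical bundle and, with a canonical symplectic form, is the sum of a holomorphic gluing datum on $(E,C)$ and $(Q,C)$ with $\varphi={\rm id}$.
\end{lem}

\begin{proof}
The class $K_\XX+\frac12E$ restricts to the two given classes on $E$ and $Q$, and to the canonical class on the other fibers. After shrinking $D$, it is represented by a K\"ahler form $\Om$.

The line bundles $\OO(Q)$ and $\OO(E)$ are dual to each other and restrict on $C$ to $\nu_E$ and $\nu_Q$. Their canonical sections $z,w$ satisfy $zw=t$. This gives the holomorphic trivialization $\psi$.

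Choose a retraction of a neighborhood of $C$ onto $C$ with fibers orthogonal to $C$. Identify $\OO(Q)$ near $C$ with the pull--back of $\nu_E$, and identify $\OO(E)$ dually. Then $(z,w)$ identifies a neighborhood of $C$ with a neighborhood of the zero section of $\nu_E\oplus\nu_Q$. This identification is complex linear along $C$.

Choose a Hermitian metric and a unitary connection on $\nu_E$, and the dual ones on $\nu_Q$. Let $\alpha_E$ and $\alpha_Q$ be the angular forms, and set
\[
\Om_0=\Om|_C+\tfrac12\,d\left(|z|^2\alpha_E+|w|^2\alpha_Q\right).
\]
Near $C$, both $\Om$ and $\Om_0$ tame the complex structure. They agree on $TC$, so $\Om_0-\Om=d\eta$ with $|\eta|=O(\varrho)$, where $\varrho$ is the distance from $C$. Choose a cut--off function $\chi$ which equals $1$ near $C$, has small support, and has $\varrho\,|d\chi|$ uniformly small. Then $\Om'=\Om+d(\chi\eta)$ tames the complex structure everywhere. By Moser's theorem, $\Om$ and $\Om'$ induce symplectomorphic forms on each smooth fiber.

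Let $t>0$ be small. Near $C$, the restriction of $\Om'$ to the fiber $\{zw=t\}$ has the form~\eqref{e:neck}, with $s=\frac12(|z|^2-|w|^2)$. Consider symplectic parallel transport from this fiber to $t^{-1}(0)$ along the real axis. Near $C$, it preserves the projection to $C$, the function $s$ and the arguments of $z$ and $w$. It therefore collapses $\{s=0\}$ onto $C$, and identifies the two symplectic cuts of the fiber with $(E,\Om')$ and $(Q,\Om')$, glued by $\psi$.
\end{proof}

\section{Degenerations of Horikawa surfaces}\label{s:degen}

From now on $r\geq3$ is odd and $g=r-1$. The aim of this section is Proposition~\ref{p:sum}, which writes both Horikawa surfaces as symplectic sums. We first describe the summands.

Let $y$ be an affine coordinate on $\CP^1$, and let $a(y)$ be a monic polynomial of degree $2r$ with distinct roots. Let
\[
h\colon C\to\CP^1,\qquad C\colon\ z^2=a(y),
\]
be the associated hyperelliptic curve of genus $g$. We denote by $p$ and $q$ the two points over $y=\infty$.

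{\bf The elliptic summand.} View $\F_{2r}$ as the compactification of $\OO(-2r)$, with fiber coordinate $x$ and $\Delta=\{x=0\}$. The sections of $\OO(4\Delta+10rf)$ are the polynomials
\[
G=a_0(y)+a_1(y)x+\cdots+a_4(y)x^4,\qquad \deg a_i\leq 2r(i+1).
\]
Let $\UU$ be the set of those $G$ for which $a_0$ is monic of degree $2r$ with distinct roots, and the curve $\{G=0\}\subset\F_{2r}$ is smooth and transverse to the fiber over $\infty$.

For $G\in\UU$, let $E_G$ be the double cover $z^2=G$ of $\F_{2r}$. The branch curve is smooth and ample, so $H^1(E_G;\Z)=0$. Let $F\subset E_G$ be the fiber over $\infty$, which is a torus. Since $K_{\F_{2r}}=-2\Delta-(2r+2)f$, we have
\begin{equation}\label{e:KE}
K_{E_G}=(3r-2)F.
\end{equation}
When $a_0=a$, the preimage of $\Delta$ is the curve $C$. It meets $F$ transversely at $p$ and $q$, and its normal bundle is
\begin{equation}\label{e:nuE}
\nu_E=h^*\OO(-2r).
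\end{equation}
The class $K_{E_G}+\frac12C$ is the pull--back of $\frac12\Delta+(3r-2)f$, which is ample.

{\bf The ruled summand.} Let $\LL\in\Pic^0(C)$. By Riemann--Roch, $h_*\LL$ is a rank two bundle of degree $-r$. Let $Q_\LL=\mathbb P(h_*\LL)$ be the ruled surface of its rank one quotients. The surjection $h^*h_*\LL\to\LL$ embeds $C$ in $Q_\LL$ as a bisection, with $\OO(1)|_C=\LL$. Using a Poincar\'e line bundle, we get a holomorphic family of pairs $(Q_\LL,C)$ over $\Pic^0(C)$.

\begin{lem}\label{l:ruled}
\leavevmode
\begin{enumerate}
\item The normal bundle of $C$ in $Q_\LL$ is $\LL^2\otimes h^*\OO(2r)$.
\item The class $K_{Q_\LL}+\frac32C$ is ample.
\item Suppose that $C$ is embedded as a bisection in $\F_e$, with $e$ odd, so that the ruling restricts to $h$. Then $(\F_e,C)\cong(Q_\LL,C)$ for some $\LL\in\Pic^0(C)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The relative canonical bundle of $C$ over $\CP^1$ is $h^*\OO(r)$. That of $Q_\LL$ restricts on $C$ to $\LL^{-2}\otimes h^*\det(h_*\LL)=\LL^{-2}\otimes h^*\OO(-r)$. The claim follows by adjunction.

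(2) The class $K_{Q_\LL}+C$ has degree $0$ on the fibers and degree $2r-4$ on $C$, so it equals $(r-2)f$. The curve $C$ is irreducible with $C^2=4r>0$, hence nef. Therefore $(r-2)f+\frac12C$ has positive square and is positive on every curve.

(3) Since $e$ and $r$ are odd, we can write $\F_e=\mathbb P(V)$ with $\deg V=-r$. Put $\LL=\OO(1)|_C$. The bundle $\OO(1)\otimes\OO(-C)$ has degree $-1$ on the fibers, so its direct images vanish. Hence restriction gives an isomorphism $V\cong h_*\LL$. By Riemann--Roch, $\deg\LL=0$.
\end{proof}

\begin{prop}\label{p:sum}
Let $a$ be any monic polynomial of degree $2r$ with distinct roots, and let $X$ be $X_\I(r)$ or $X_\II(r)$. There are $G\in\UU$ with $a_0=a$, and $\LL\in\Pic^0(C)$, such that $X$ with a canonical symplectic form is the sum of a holomorphic gluing datum on $(E_G,C)$ and $(Q_\LL,C)$ with $\varphi={\rm id}$.
\end{prop}

\begin{proof}
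Put $e=1$ for $X_\I(r)$ and $e=r$ for $X_\II(r)$. Let $P=\F_{2e}$, viewed as the compactification of $\OO(-2e)$. Let $R\in|2\Delta+2ef|$ be the union of the zero section $\Delta$ and the section at infinity.

Factor $a=a'a''$ with $\deg a'=r-e$ and $\deg a''=r+e$. The graph of the meromorphic section $a'/a''$ of $\OO(-2e)$ is a section
\[
\sigma\in|\Delta+(r+e)f|,\qquad \sigma^2=2r.
\]
It meets $R$ transversely, exactly over the roots of $a$. Let $\rho$ and $s$ be equations of $R$ and $\sigma$.

Choose a section $b$ of
\[
\OO(R+4\sigma)=\OO(6\Delta+(4r+6e)f)
\]
whose restriction to $\sigma$ has $10r$ simple zeros, none of them over $\infty$ or over a root of $a$. For $e=1$ this is possible because the bundle is very ample. For $e=r$ it is possible because $R+4\sigma\sim\Delta+5\sigma$, the system $|5\sigma|$ has no base points, and $\Delta\cap\sigma=\emptyset$.

Consider the curves
\[
B_t=\{\rho s^4+t^4b=0\}\subset P,\qquad t\in D.
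\]
Blow up $P\times D$ along $\sigma\times\{0\}$, and let $\mathcal B$ be the proper transform of $\bigcup_tB_t\times\{t\}$. The new central fiber is $P\cup P'$, where $P'\cong\F_{2r}$ is the exceptional divisor. On $P'$, the ratio $x=t/s$ is a fiber coordinate which vanishes on the negative section $P\cap P'$. In the chart with coordinates $s$ and $x$, the divisor $\mathcal B$ has equation $\rho+x^4b=0$.

It follows that $\mathcal B$ meets $P$ in $R$. After rescaling its equation by a constant, $\mathcal B$ meets $P'$ in the curve
\[
G=a(y)+a_4(y)x^4=0,
\]
where $a_4$ is a nonzero multiple of $b|_\sigma$. By our choice of $b$, we have $G\in\UU$. Thus, near the central fiber, $\mathcal B$ is smooth and transverse to $P$, to $P'$ and to $P\cap P'$. In particular, $B_t$ is smooth for small $t\neq0$.

The class $R+4\sigma-4P'$ of $\mathcal B$ is divisible by $2$. After shrinking $D$, the double cover $\XX$ branched along $\mathcal B$ is smooth. Its central fiber is the transverse union of $E_G$ and the double cover $Q$ of $P$ branched along $R$. These two surfaces meet along $C$.

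The surface $Q$ is ruled, with disjoint sections of squares $\pm e$, so $Q\cong\F_e$. Since $e$ is odd, Lemma~\ref{l:ruled} shows that $(Q,C)\cong(Q_\LL,C)$ for some $\LL$. The hypotheses of Lemma~\ref{l:smoothing} are therefore satisfied.

It remains to identify the general fiber, which is the double cover of $P$ branched along $B_t$. If $e=r$, every curve in $|6\Delta+10rf|$ contains $\Delta$, so the general fiber is $X_\II(r)$. If $e=1$, deform $\F_2$ to $\F_0$. The bundle $\OO(B_t)$ is ample, so its first cohomology vanishes, and $B_t$ deforms to a smooth curve in $|6\Delta+4rf|$ on $\F_0$. The canonical bundles of the double covers remain ample. Hence the general fiber is canonically symplectomorphic to $X_\I(r)$.
\end{proof}

\section{Loops of symplectic bisections}\label{s:loops}

This section contains the main step of the proof. For a complex line bundle $\NN$ on $C\times S^1$, write
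\[
c_1(\NN)=n\cdot([{\rm pt}]\times1)+\tw(\NN)\times[S^1],\qquad n\in\Z,\quad\tw(\NN)\in H^1(C;\Z),
\]
where $[{\rm pt}]$ and $[S^1]$ are the generators of $H^2(C;\Z)$ and $H^1(S^1;\Z)$. We call $\tw(\NN)$ the \emph{twist} of $\NN$. It is additive under tensor product, and $\NN$ is trivial if and only if $n=0$ and $\tw(\NN)=0$.

Suppose that $E=E_G$ and a K\"ahler form $\om$ in the class $K_E+\frac12C$ have been fixed.

\begin{defi}\label{d:loop}
A \emph{loop} is a smooth family $(E_t,\om_t,C_t,F_t)$, $t\in[0,1]$, which equals $(E,\om,C,F)$ for $t$ near $0$ and $1$, and satisfies the following conditions:
\begin{itemize}
\item $C_t$ and $F_t$ are symplectic surfaces in the symplectic four--manifold $(E_t,\om_t)$, meeting transversely and positively in two points;
\item $[\om_t]=K_{E_t}+\frac12C_t$.
\end{itemize}
\end{defi}

A loop has a monodromy in the mapping class group of $(C,\{p,q\})$. The monodromies of all loops form a subgroup, which we call $\Gamma$. We write $t_c$ for the Dehn twist about a curve $c$.

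\begin{prop}\label{p:loops}
There is a choice of $G\in\UU$ and $\om$ with the following property. For every $u\in H^1(C;\Z)$ there are a loop and diffeomorphisms $\varphi_t\colon C_t\to C$, equal to the identity for $t$ near $0$ and $1$, such that the normal bundles of the $C_t$ form a line bundle $\NN_E$ on $C\times S^1$ with
\[
\tw(\NN_E)=(3r-2)u.
\]
\end{prop}

We prove the proposition after three lemmas.

Choose a simple arc in the $y$--plane through the $2r=2g+2$ roots of $a$. The preimages of its successive segments form a chain of simple closed curves $c_1,\ldots,c_{2g+1}$ in $C\setminus\{p,q\}$.

\begin{lem}\label{l:chain}
For any choice of $G$, $\om$ and the arc, $t_{c_i}\in\Gamma$ for $i=1,\ldots,2g+1$.
\end{lem}

\begin{proof}
Let $\mathcal A$ be the space of monic polynomials of degree $2r$ with distinct roots. The set $\UU$ is the complement of a proper algebraic subset in the product of $\mathcal A$ with a vector space. Hence $G\mapsto a_0$ induces a surjection $\pi_1(\UU)\to\pi_1(\mathcal A)$.

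A closed path in $\UU$ gives a family of complex surfaces on which $K+\frac12C$ is ample. By convexity, we can choose K\"ahler forms in these classes which agree with $\om$ near the ends. This produces a loop, whose monodromy is that of the curves $z^2=a_0(y)$. The half twist along the $i$--th segment has monodromy $t_{c_i}$.
\end{proof}

These twists all commute with the hyperelliptic involution. The next lemma provides one more twist, which does not.

\begin{lem}\label{l:unpaired}
There are $G\in\UU$, a form $\om$ and a circle in the $y$--plane enclosing exactly four roots of $a_0$, such that $t_d\in\Gamma$, where $d$ is one of the two lifts of the circle to $C$.
\end{lem}

\begin{proof}
We first construct a degeneration of $\F_{2r}$ to $\F_{2r+2}$. Take the restrictions of $\OO(-2r-2)$ to $\{y\neq\infty\}$ and to $\{y\neq0\}$. Let $x'$ be the fiber coordinate over the affine line. For $\varepsilon\in\C$, glue the first piece to the second by
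\[
x'\longmapsto x'-\varepsilon/y.
\]
Compactifying the fibers gives a family of ruled surfaces $S_\varepsilon$, with $S_0=\F_{2r+2}$.

The equation $yx'=\varepsilon$ in the first chart, together with the zero section of the second chart, defines a family of divisors $D_\varepsilon\subset S_\varepsilon$. The divisor $D_0$ is the union of the negative section $\Delta'$ of $S_0$ and the fiber $f_0$ over $y=0$. For $\varepsilon\neq0$, the divisor $D_\varepsilon$ is a section of square $(\Delta'+f_0)^2=-2r$. Hence
\[
(S_\varepsilon,D_\varepsilon)\cong(\F_{2r},\Delta)\qquad\text{for }\varepsilon\neq0.
\]

On $S_0$, the class $4D_0+10rf=4\Delta'+(10r+4)f$ has degree $2r-4>0$ on $\Delta'$. It is therefore very ample, with vanishing first cohomology. Choose a general curve $B_0$ in this class, and extend it to smooth curves $B_\varepsilon\in|4D_\varepsilon+10rf|$ for small $\varepsilon$. Let $E_\varepsilon$ be the double cover of $S_\varepsilon$ branched along $B_\varepsilon$, and let $C_\varepsilon$ be the preimage of $D_\varepsilon$.

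For small $\varepsilon\neq0$, the pair $(E_\varepsilon,C_\varepsilon)$ is of the form $(E_G,C)$ with $G\in\UU$. The roots of $a_0$ are the $y$--coordinates of the points of $B_\varepsilon\cap D_\varepsilon$. Four of these points converge to the points of $B_0\cap f_0$, where $x'\neq0$, so they satisfy $|y|=O(|\varepsilon|)$. The other $2r-4$ converge to the points of $B_0\cap\Delta'$, where $y\neq0$. Thus the circle $|y|=|\varepsilon|^{1/2}$ encloses exactly four roots.

The class $K_{E_0}+\frac12C_0$ is the pull--back of $\frac12\Delta'+(3r-\frac32)f$. This is ample, because $3r-\frac32>r+1$. We can therefore choose K\"ahler forms $\om_\varepsilon$ in the classes $K_{E_\varepsilon}+\frac12C_\varepsilon$, depending smoothly on $\varepsilon$ near $0$.

The curve $C_0$ has exactly two nodes, which lie over the point $y=x'=0$. The covering is unramified there. Choose \emph{one} of the nodes, and use $(y,x')$ as coordinates on a small ball $N$ around it, in $E_0$ and in the nearby $E_\varepsilon$. Fix a compactly supported function $\chi$ on $N$ which equals $1$ near the origin.

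For $\theta\in[0,2\pi]$, let $C_{\varepsilon,\theta}\subset E_\varepsilon$ be equal to $C_\varepsilon$ outside $N$, and given in $N$ by
\begin{equation}\label{e:rotate}
yx'=\varepsilon\left(1+(e^{i\theta}-1)\chi\right).
\end{equation}
Where $\chi=1$, this is the smooth complex curve $yx'=\varepsilon e^{i\theta}$. On the rest of $N$, it converges in the $C^1$ topology to a smooth part of $C_0$ as $\varepsilon\to0$, uniformly in $\theta$. So for small $\varepsilon\neq0$, every $C_{\varepsilon,\theta}$ is a smooth symplectic surface.

Fix such an $\varepsilon$, and take $(E,\om,C)=(E_\varepsilon,\om_\varepsilon,C_\varepsilon)$. After reparametrizing, the surfaces $C_{\varepsilon,\theta}$ define a loop in which $E$, $\om$ and $F$ are constant. Equation~\eqref{e:rotate} rotates the smoothing parameter of the chosen node once, and leaves the other node alone. By the Picard--Lefschetz theorem, the monodromy is the Dehn twist about the vanishing cycle of the chosen node. This cycle is a lift of the circle $|y|=|\varepsilon|^{1/2}$.
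\end{proof}

Fix $G$ and $\om$ as in Lemma~\ref{l:unpaired}. Choose the arc so that it starts with the four enclosed roots and crosses the circle once. Then $d$ is a boundary component of a regular neighborhood of $c_1\cup c_2\cup c_3$. It meets $c_4$ once and is disjoint from the other $c_i$.

\begin{lem}\label{l:push}
For every $\gamma\in H_1(C;\Z)$, the group $\Gamma$ contains a mapping class which fixes $q$ and pushes $p$ along a closed path representing $\gamma$.
\end{lem}

\begin{proof}
Let $\Sigma\subset C$ be the preimage of a disk in the $y$--plane which contains the circle and the first $2g$ segments of the arc, but not the last root. We choose the disk so that the last segment crosses its boundary once. Then $\Sigma$ has genus $g\geq2$ and one boundary component. Its complement in $C$ is a disk containing $p$ and $q$.

The curves $c_1,\ldots,c_{2g},d$ are the Humphries curves of $\Sigma$, whose Dehn twists generate the mapping class group $\Mod(\Sigma)$ \cite{Hu, Wa}. By Lemmas~\ref{l:chain} and~\ref{l:unpaired}, $\Gamma$ contains the image of $\Mod(\Sigma)$.

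The curve $c=c_{2g+1}$ crosses the disk $C\setminus\Sigma$ in one arc. The hyperelliptic involution exchanges the two sides of this arc, so $p$ and $q$ lie on opposite sides. Slide the arc out of the disk across the side containing $p$. We get a curve $c'\subset\Sigma$ which, after an isotopy, bounds with $c$ an annulus containing $p$ but not $q$.

Both $t_c$ and $t_{c'}$ lie in $\Gamma$. The product $t_ct_{c'}^{-1}$ is the push of $p$ once around the annulus \cite[Section~4.2]{FM}. This proves the lemma for the primitive class $[c]$.

The group $\Mod(\Sigma)$ acts transitively on the primitive classes of $H_1(C;\Z)$. Conjugating by its elements and taking products, we obtain every $\gamma$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:loops}]
Take a loop whose monodromy is given by Lemma~\ref{l:push} for a class $\gamma$. Identifying its ends, we get a bundle $\mathcal E\to S^1$ with fiber $E$. It contains subbundles $\mathcal C$ and $\mathcal F$ with fibers $C$ and $F$.

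Since the monodromy is a point push, there is a trivialization $\mathcal C\cong C\times S^1$ which is the identity on the base fiber, and in which $\mathcal C\cap\mathcal F$ is the union of $\{q\}\times S^1$ and the graph of a closed path representing $\gamma$. This trivialization defines the maps $\varphi_t$.

Let $T^v$ denote vertical tangent bundles. Since $H^1(E;\Z)=0$, the Wang sequence shows that $H^2(\mathcal E;\Z)\to H^2(E;\Z)$ is injective. Therefore~\eqref{e:KE} gives
\[
c_1(T^v\mathcal E)=-(3r-2)\PD[\mathcal F].
\]
Over $\mathcal C$ we have the symplectic splitting $T^v\mathcal E=T^v\mathcal C\oplus\NN_E$. Hence
\[
c_1(\NN_E)=-c_1(T^v\mathcal C)-(3r-2)\PD[\mathcal C\cap\mathcal F].
\]
The bundle $T^v\mathcal C$ is pulled back from $C$, so its twist is zero. The class $\PD[\mathcal C\cap\mathcal F]$ has $H^1(C;\Z)$--component $\pm\PD(\gamma)$, with a sign that depends only on orientation conventions. Thus
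\[
\tw(\NN_E)=\mp(3r-2)\PD(\gamma).
\]
Since $\gamma$ is arbitrary, the proposition follows.
\end{proof}

\section{The proof of Theorem~\ref{t:main}}\label{s:proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Fix $G$, $E=E_G$ and $\om$ as in Proposition~\ref{p:loops}, and let $a$ be the constant term $a_0$ of $G$. Apply Proposition~\ref{p:sum} with this $a$. It presents $X_\I(r)$ and $X_\II(r)$, with canonical symplectic forms, as sums of holomorphic gluing data on
\[
(E_{G_0},C),\ (Q_{\LL_0},C)\qquad\text{and}\qquad(E_{G_1},C),\ (Q_{\LL_1},C),
\]
respectively. By Lemma~\ref{l:path}, it suffices to join these two data by a path of gluing data.

The elements of $\UU$ with constant term $a$ form a Zariski open subset of an affine space, which is connected. On this set, the curve $C$ and its normal bundle~\eqref{e:nuE} are constant. We may therefore deform both data so that their first summand is $(E,\om,C)$. By convexity, we may also assume that their second summands carry K\"ahler forms. Let $\psi_0$ and $\psi_1$ be the trivializations of the two resulting data.

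Choose a smooth path $\LL_t$ in $\Pic^0(C)$ from $\LL_0$ to $\LL_1$. By Lemma~\ref{l:ruled}(2), the surfaces $Q_{\LL_t}$ carry K\"ahler forms in the classes $K+\frac32C$, which we choose smoothly in $t$ and equal to the given ones at the ends.

The normal bundles of $C$ in the $Q_{\LL_t}$ form a line bundle on $C\times[0,1]$. The trivializations $\psi_0$ and $\psi_1$ identify its restrictions to both ends with $\nu_E^{-1}$. We obtain a line bundle $\NN_Q$ on $C\times S^1$, of degree $4r$ on $C$. Set
\[
w=\tw(\NN_Q)\in H^1(C;\Z).
\]

Restricting a Poincar\'e bundle to closed paths and taking the twist gives the usual isomorphism $\pi_1(\Pic^0(C))\cong H^1(C;\Z)$. By Lemma~\ref{l:ruled}(1), inserting into $\LL_t$ a closed path of class $v$ changes $w$ to $w+2v$. Since $r$ is odd, $3r-2$ is odd. We may therefore choose the path so that
\[
w=-(3r-2)u\qquad\text{for some }u\in H^1(C;\Z).
\]

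Now take the loop $(E_t,\om_t,C_t,F_t)$ and the maps $\varphi_t$ given by Proposition~\ref{p:loops} for this $u$. The line bundle $\NN_E\otimes\NN_Q$ has degree zero on $C$ and twist zero, so it is trivial. Choose a trivialization. After multiplying it by a nowhere zero function pulled back from $C$, we may assume that it equals $\psi_0$ over the base point of $S^1$.

Cutting $S^1$ open at the base point, we get trivializations $\psi_t$, $t\in[0,1]$. By the definition of $\NN_Q$, they start at $\psi_0$ and end at $\psi_1$. Thus
\[
(E_t,\om_t,C_t),\qquad(Q_{\LL_t},C),\qquad\varphi_t,\qquad\psi_t
\]
is a path of gluing data joining the two given ones. By Lemma~\ref{l:path}, $X_\I(r)$ and $X_\II(r)$ are canonically symplectomorphic.
\end{proof}

\begin{rem}
When $r$ is even, so is $3r-2$, and the deformations of both summands produce only even twists. This agrees with (H3), according to which $X_\I(r)$ and $X_\II(r)$ are then not homotopy equivalent.
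\end{rem}

\end{document}
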